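\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Sz}{\operatorname{Sz}}
\newcommand{\Cz}{\operatorname{Cz}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}
\title{Szlenk indices and the uniform structure of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space is uniformly homeomorphic to $c_0$ if and only if its dual is isomorphic to $\ell_1$ and its Szlenk index is summable. In particular, $c_0$ is not determined by its uniform structure. We also prove that the Szlenk index of a separable Banach space, whatever its value, is invariant under Lipschitz isomorphisms.
\end{abstract}

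\maketitle

\section{Introduction}

For $1<p<\infty$, a Banach space uniformly homeomorphic to $\ell_p$ is linearly isomorphic to $\ell_p$ \cite{JLS}, and a Banach space Lipschitz isomorphic to $c_0$ is linearly isomorphic to $c_0$ \cite{GKL1}. Godefroy, Kalton and Lancien \cite{GKL} showed that finite values of the convex Szlenk index are quantitatively preserved by uniform homeomorphisms. They deduced that a space uniformly homeomorphic to $c_0$ is an isomorphic predual of $\ell_1$ with summable Szlenk index, and asked whether it must be isomorphic to $c_0$. This is so for complemented subspaces of $C(K)$-spaces \cite{JLS}. Kalton \cite{K3} found two non-isomorphic, uniformly homeomorphic subspaces of $c_0$, but the question for $c_0$ itself remained open; see \cite[Problem 6.8]{CFL}.

We answer it negatively, by showing that the necessary conditions of \cite{GKL} are sufficient (Theorem \ref{main}):
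\begin{quote}
\emph{A Banach space $X$ is uniformly homeomorphic to $c_0$ if and only if $X^*$ is isomorphic to $\ell_1$ and $X$ has summable Szlenk index.}
\end{quote}
Applied to an example of Argyros, Gasparis and Motakis \cite{AGM}, this gives a space uniformly homeomorphic to $c_0$ which contains no linear copy of $c_0$.

Our second result extends the invariance theorem of \cite{GKL} to all ordinals. By Ribe's example \cite{R}, this is impossible for uniform homeomorphisms. For Lipschitz isomorphisms, Dutrieux \cite{D} bounded the Szlenk index of one space by an unspecified universal function of the index of the other. Whether the two indices are equal is recorded as open in \cite[Section 8.7]{BaL} and \cite{CHRS}. The question does not reduce to a linear one, since Lipschitz isomorphic separable spaces need not be linearly isomorphic \cite{OA}. We prove (Theorem \ref{lip}):
\begin{quote}
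\emph{Lipschitz isomorphic separable Banach spaces have the same Szlenk index.}
\end{quote}

The paper is organized as follows. In Section 2 summability of the Szlenk index is used to approximate the identity of the dual ball by finite-valued maps of small variation (Proposition \ref{approx}). In Section 3 we attach to certain matrices a space which is uniformly homeomorphic to $c_0$ (Theorem \ref{model}), and we show that every separable space with summable Szlenk index embeds linearly into one of these spaces (Theorem \ref{embed}). This already answers the question on $c_0$. Section 4 provides uniformly continuous sections for quotient maps (Theorem \ref{split}). The two main theorems are proved in Section 5, where we also classify the separable $C(K)$-spaces up to Lipschitz isomorphism (Corollary \ref{CK}).

\section{The Szlenk index and approximation in the dual ball}

All Banach spaces are real. We write $X\cong Y$ if $X$ and $Y$ are linearly isomorphic, and $X\sim Y$ if they are uniformly homeomorphic. The modulus of continuity of a map $g$ is denoted by $\omega(g,t)$.

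We follow the notation of \cite{GKL}. For a weak$^*$-compact set $K\subset X^*$ and $\epsilon>0$, let $\iota_\epsilon K$ be the set of $f\in K$ such that $\diam(O\cap K)>\epsilon$ for every weak$^*$-neighborhood $O$ of $f$. Let $\hat\iota_\epsilon K$ be its weak$^*$-closed convex hull. Both operations are iterated transfinitely, with intersections at limit ordinals. The least $\alpha$ with $\iota_\epsilon^\alpha B_{X^*}=\emptyset$ is $\Sz(X,\epsilon)$, and the least $\alpha$ with $\hat\iota_\epsilon^\alpha B_{X^*}=\emptyset$ is $\Cz(X,\epsilon)$; the value is $\infty$ if there is no such $\alpha$. The suprema over $\epsilon>0$ are the \emph{Szlenk index} $\Sz(X)$ and the \emph{convex Szlenk index} $\Cz(X)$. The Szlenk index is \emph{summable}, with constant $\kappa_0$, if
$$\iota_{\epsilon_1}\cdots\iota_{\epsilon_l}B_{X^*}\ne\emptyset\quad\Longrightarrow\quad \epsilon_1+\dots+\epsilon_l\le\kappa_0 .$$
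This property passes to isomorphs, subspaces and quotients (see \cite{CFL}, where it is called $\mathsf A_\infty$). We shall use the following theorem from \cite{GKL}.

\begin{Thm}[{\cite[Theorem 5.6]{GKL}}]\label{necessary}
If $X\sim c_0$, then $X^*\cong\ell_1$ and $X$ has summable Szlenk index.
\end{Thm}

\begin{Lem}\label{potential}
Suppose $X$ has summable Szlenk index with constant $\kappa_0$, and let $m\in\mathbb N$. There is a function $\phi_m:B_{X^*}\to[0,\kappa_0]$ such that every $g\in B_{X^*}$ has a weak$^*$-neighborhood $O$ with
\begin{equation}\label{pot}
\|f-g\|\le\phi_m(g)-\phi_m(f)+\frac1m\qquad(f\in O\cap B_{X^*}).
\end{equation}
\end{Lem}

\begin{proof}
Consider the nonempty sets $A=\iota_{\epsilon_1}\cdots\iota_{\epsilon_l}B_{X^*}$, where $l\ge0$ and the $\epsilon_i$ are positive multiples of $1/m$. By summability only finitely many tuples $(\epsilon_i)$ occur. Let $\phi_m(f)$ be the maximum of $\sum\epsilon_i$ over the tuples for which $f\in A$.

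Given $g$, choose $O$ disjoint from each of these sets which does not contain $g$. We also require that $\diam(O\cap A)\le\epsilon$ whenever $\epsilon\le2$ is a positive multiple of $1/m$ and $g\in A\setminus\iota_\epsilon A$.

Let $f\in O\cap B_{X^*}$, and let $A\ni f$ realize $\phi_m(f)$. Then $g\in A$, so $\phi_m(g)\ge\phi_m(f)$. This proves \eqref{pot} if $\|f-g\|\le1/m$. Otherwise let $\epsilon$ be the largest multiple of $1/m$ strictly less than $\|f-g\|$. Then $g\in\iota_\epsilon A$, and so $\phi_m(g)\ge\phi_m(f)+\epsilon$.
\end{proof}

If $X$ is separable, we fix a dense sequence $(x_i)$ in $B_X$ and put $|f|_w=\sum_{i\ge1}2^{-i}|f(x_i)|$. This norm on $X^*$ satisfies $|f|_w\le\|f\|$ and induces the weak$^*$-topology on bounded sets.

\begin{Prop}\label{approx}
Suppose $X$ is separable and has summable Szlenk index with constant $\kappa_0$. Put $\kappa=\kappa_0+1$. Let $(m_n)$ be an increasing sequence of positive integers, and let $\delta_n>0$ decrease to $0$. There are maps $p_n:B_{X^*}\to B_{X^*}$ with finite range such that, for every $f\in B_{X^*}$:
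\begin{enumerate}
\item $|f-p_nf|_w\le\delta_n$ for all $n$;
\item if $n_0\le n_1\le\dots\le n_k$ and $k\le m_{n_0}$, then
$$\sum_{i=1}^k\|p_{n_i}f-p_{n_{i-1}}f\|\le\kappa;$$
\item $\|f-p_nf\|\to0$.
\end{enumerate}
\end{Prop}

\begin{proof}
For each $g\in B_{X^*}$ and each $n$, choose a closed weak$^*$-neighborhood $O_n(g)$ of $g$ relative to $B_{X^*}$, on which $|f-g|_w\le\delta_n$ and \eqref{pot} holds for all $m\le m_n$.

We build a finitely branching tree of weak$^*$-compact sets, with root $B_{X^*}$ at level $0$. A set $A$ of level $n-1$ is covered by finitely many sets $A\cap O_n(g)$ with $g\in A$. These are its successors, and we call $g$ the center of $A\cap O_n(g)$. For each $f$ choose a branch all of whose sets contain $f$, and let $p_nf$ be the center of its set of level $n$.

Then $f\in O_n(p_nf)$, which gives (1). Also $p_{n'}f\in O_n(p_nf)$ for $n'\ge n$. Hence (2) follows by adding $k$ instances of \eqref{pot} with $m=k$.

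If $(p_nf)$ were not norm Cauchy, there would be $\epsilon>0$ and infinitely many successive pairs $n<n'$ with $\|p_{n'}f-p_nf\|>\epsilon$. Since $m_n\to\infty$, this contradicts (2). By (1) the limit is $f$.
\end{proof}

\section{Matrices and uniform homeomorphisms}

Let $\Gamma$ be an infinite set, and let $a,b:\Gamma\to\mathbb N=\{1,2,\dots\}$ be maps such that $a\le b$ and each set $\{\gamma:b(\gamma)\le n\}$ is finite. Let $(c(\gamma,\eta))_{\gamma,\eta\in\Gamma}$ be a real matrix. We call $\gamma$ \emph{terminal} if $c(\gamma,\eta)=0$ for all $\eta$. Fix $\Lambda\ge1$ and put
$$\epsilon_n=(4\Lambda)^{-2n}.$$
The matrix is \emph{admissible} if, for every $\gamma$:
\begin{enumerate}
\item[(A1)] $\sum_\eta|c(\gamma,\eta)|\le\Lambda$, and $c(\gamma,\eta)=0$ unless $a(\eta)>a(\gamma)$;
\item[(A2)] for every $n$, the sum of $|c(\gamma,\eta)|$ over the non-terminal $\eta$ with $a(\eta)\le n\le b(\eta)$ is at most $\epsilon_{a(\gamma)}$.
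\end{enumerate}
A typical row is a long average of elements $\eta$ whose intervals $[a(\eta),b(\eta)]$ are disjoint.

For $u\in\ell_\infty(\Gamma)$ and $n\ge0$ put
$$s_n(u)=\sup\{|u(\gamma)|:a(\gamma)>n\},$$
so that $s_0(u)=\|u\|$. Let $Z=\{u\in\ell_\infty(\Gamma):s_n(u)\to0\}$. This is a Banach space containing $c_0(\Gamma)$. Let $Z_0$ be the subspace of those $u\in Z$ which vanish at terminal elements. The formula $Cx(\gamma)=\sum_\eta c(\gamma,\eta)x(\eta)$ defines an operator $C:Z\to Z_0$ of norm at most $\Lambda$. We consider the Banach space
\begin{equation}\label{Y}
Y=\{x\in Z:\ x-Cx\in c_0(\Gamma)\}.
\end{equation}

This definition is in the spirit of Bourgain and Delbaen \cite{BD}. The map $I-C$ need not be an isomorphism of $Y$ onto $c_0(\Gamma)$, and we shall correct it by a nonlinear map into $c_0(\Gamma)$. The correction is a truncation at a level read from the tail of the vector. Truncations of this kind go back to the lifting of Aharoni and Lindenstrauss \cite{AL}.

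\begin{Thm}\label{model}
If the matrix is admissible, there is a Lipschitz bijection $U:Y\to c_0(\Gamma)$ such that $\omega(U^{-1},t)\le L(t+\sqrt t)$ for all $t>0$, where $L$ depends only on $\Lambda$. In particular $Y\sim c_0$.
\end{Thm}

\begin{proof}
Define $\Theta:Z\to Z$ by
$$\Theta u(\gamma)=\sgn u(\gamma)\,\Big(\min\big(|u(\gamma)|,b(\gamma)\big)-s_{b(\gamma)}(u)\Big)_+ .$$
Then $|\Theta u|\le|u|$, and
\begin{align}
|\Theta u(\gamma)-\Theta v(\gamma)|&\le|u(\gamma)-v(\gamma)|+s_{b(\gamma)}(u-v),\label{T1}\\
|\Theta u(\gamma)|&\le s_{a(\gamma)-1}(u)-s_{b(\gamma)}(u).\label{T2}
\end{align}
If $b(\gamma)\ge\|u\|$, then $|u(\gamma)-\Theta u(\gamma)|\le s_{b(\gamma)}(u)$. Hence $u-\Theta u\in c_0(\Gamma)$.

Define a Lipschitz map $U:Z\to Z$ by
$$Ux=x-\Theta(Cx).$$
As $Ux-(x-Cx)\in c_0(\Gamma)$, we have $Ux\in c_0(\Gamma)$ if and only if $x\in Y$. It is therefore enough to invert $U$ on $Z$. Put $F=C\circ\Theta:Z_0\to Z_0$. We shall prove that $I-F$ is a bijection of $Z_0$ and that
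\begin{equation}\label{inv}
\|u-v\|\le30\Lambda^2(\delta+\sqrt\delta),\quad\text{where }\delta=\|(u-Fu)-(v-Fv)\|.
\end{equation}
The theorem then follows. Indeed, $Ux=\xi$ holds exactly when $x=\xi+\Theta u$ for some $u\in Z_0$ with $u-Fu=C\xi$, namely $u=Cx$. Thus $U^{-1}\xi=\xi+\Theta(I-F)^{-1}C\xi$.

We need two estimates on $F$. By (A1) and \eqref{T1},
\begin{equation}\label{F1}
s_n(Fu-Fv)\le2\Lambda\,s_{n+1}(u-v).
\end{equation}
Next, for $u\in Z_0$ the vector $\Theta u$ vanishes at terminal elements. So \eqref{T2} and (A2) give
\begin{align*}
|Fu(\gamma)|&\le\sum_{\eta\text{ non-terminal}}|c(\gamma,\eta)|\sum_{k=a(\eta)}^{b(\eta)}\big(s_{k-1}(u)-s_k(u)\big)\\
&\le\epsilon_{a(\gamma)}\sum_{k>a(\gamma)}\big(s_{k-1}(u)-s_k(u)\big)=\epsilon_{a(\gamma)}s_{a(\gamma)}(u).
\end{align*}
Consequently
\begin{equation}\label{F2}
s_n(Fu)\le\epsilon_{n+1}s_n(u).
\end{equation}

To prove \eqref{inv}, fix $u,v\in Z_0$ and put $D_n=s_n(u-v)$. Let $N$ be the least positive integer with $\min(s_N(u),s_N(v))<N$. For $n\ge N$ we have $s_n(u)+s_n(v)\le2N+D_n$. By \eqref{F2}, $D_n\le\delta+\epsilon_{n+1}(2N+D_n)$, whence
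$$D_n\le2\delta+4N\epsilon_{n+1}\le2\delta+(2\Lambda)^{-2n}\qquad(n\ge N).$$
By \eqref{F1}, $D_n\le\delta+2\Lambda D_{n+1}$, and so $D_n+\delta\le2\Lambda(D_{n+1}+\delta)$. It follows that for every $k\ge0$
$$D_N\le(2\Lambda)^k(D_{N+k}+\delta)\le3(2\Lambda)^k\delta+(2\Lambda)^{-k}.$$
If $\delta>0$ we take the least $k\ge0$ with $(2\Lambda)^{-k}\le\sqrt\delta$, and if $\delta=0$ we let $k\to\infty$. This gives
\begin{equation}\label{DN}
D_N\le7\Lambda(\delta+\sqrt\delta).
\end{equation}

Now consider $|\Theta u(\eta)-\Theta v(\eta)|$. It is zero if $\eta$ is terminal. It is also zero if $b(\eta)<N$, because then $s_{b(\eta)}(u)$ and $s_{b(\eta)}(v)$ are both at least $b(\eta)$. It is at most $2D_N$ if $a(\eta)>N$. The remaining $\eta$ are non-terminal and satisfy $a(\eta)\le N\le b(\eta)$; for them we use the bound $2D_0$. By (A1) and (A2),
$$D_0\le\delta+\|Fu-Fv\|\le\delta+2\Lambda D_N+2\epsilon_1D_0 .$$
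Since $2\epsilon_1\le\frac18$, we get $D_0\le2\delta+4\Lambda D_N$. With \eqref{DN} this proves \eqref{inv}.

By \eqref{inv} and completeness, $I-F$ is injective and has closed range. Suppose $w\in Z_0$ and $s_n(w)=0$ for some $n$. Put $u_0=0$ and $u_{k+1}=w+Fu_k$. Then \eqref{F1} gives $\|u_{n+1}-u_n\|\le(2\Lambda)^ns_n(w)=0$, so $u_n-Fu_n=w$. Such $w$ are dense in $Z_0$, and hence $I-F$ is onto.
\end{proof}

Every space with separable dual embeds into an isomorphic predual of $\ell_1$, by Freeman, Odell and Schlumprecht \cite{FOS}. As in their work, we shall take the coordinates to be functionals on the given space, each decomposed in terms of other coordinates.

\begin{Thm}\label{embed}
A separable Banach space has summable Szlenk index if and only if it is isomorphic to a subspace of a space uniformly homeomorphic to $c_0$. In that case it embeds linearly into the space \eqref{Y} of some admissible matrix.
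\end{Thm}

\begin{proof}
One implication follows from Theorem \ref{necessary}. Suppose that $X$ has summable Szlenk index. Let $\kappa$ be as in Proposition \ref{approx}, and put $\Lambda=3\kappa+5$. Apply that proposition with $\delta_n=\epsilon_n/n$ and $m_n>\kappa/\epsilon_n$.

Let $G_n$ be the finite set of all elements of $B_{X^*}$ of the form $(g-h)/\lambda$, where $g,h\in\{0\}\cup\bigcup_{k\le n}p_k(B_{X^*})$ and $\lambda>0$ is one of the numbers $4,\|g-h\|,\epsilon_1,\dots,\epsilon_n$. Put
$$\Gamma=\{(a,b,f):\ 1\le a\le b,\ f\in G_b,\ |f|_w\le1/a\}.$$
The maps $a$ and $b$ are the first two coordinates. The elements with $a=b$ will be the terminal ones.

Fix $\gamma=(a,b,f)$ with $a<b$, and write $f_n=p_nf$. Put $n_0=a+1$. As long as it exists, let $n_i$ be the least $n>n_{i-1}$ with $\|f_n-f_{n_{i-1}}\|>\epsilon_a$. Since $m_{n_0}\epsilon_a>\kappa$, Proposition \ref{approx}(2) shows that the process stops at some $n_k$ with $k<m_{n_0}$, and that
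\begin{equation}\label{var}
k\epsilon_a\le\sum_{i=1}^k\|f_{n_i}-f_{n_{i-1}}\|\le\kappa .
\end{equation}
Choose $n_{k+1}>n_k$ so that $\|f-f_{n_{k+1}-1}\|\le1/b$. For $1\le i\le k$ put
$$\lambda_i=\max(\|f_{n_i}-f_{n_i-1}\|,\epsilon_a)\le\|f_{n_i}-f_{n_{i-1}}\|+\epsilon_a .$$
The row of $\gamma$ gives the following coefficients to the following elements, coefficients being added if an element is repeated:
$$\begin{array}{cll}
4&\text{to }\big(n_0,\ n_0,\ f_{n_0}/4\big),&\\[2pt]
\epsilon_a&\text{to }\big(n_i,\ n_{i+1}-1,\ (f_{n_{i+1}-1}-f_{n_i})/\epsilon_a\big),&0\le i\le k,\\[2pt]
\lambda_i&\text{to }\big(n_i,\ n_i,\ (f_{n_i}-f_{n_i-1})/\lambda_i\big),&1\le i\le k.
\end{array}$$

These triples belong to $\Gamma$. Their functionals have norm at most $1$ by the choice of the $n_i$ and $\lambda_i$, and so lie in the required sets $G_n$. The conditions on $|\cdot|_w$ follow from $|f_{n_0}|_w\le1/a+\delta_{n_0}\le3/n_0$ and from
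$$\frac{|f_{n'}-f_n|_w}{\epsilon_a}\le\frac{2\delta_n}{\epsilon_a}\le\frac1{8n}\le\frac1{n+1}\qquad(n'\ge n>a).$$

By \eqref{var} the coefficients add up to at most $4+(\kappa+1)+2\kappa=\Lambda$, so (A1) holds. Non-terminal elements occur only in the second line, where the intervals are disjoint and the coefficient is $\epsilon_a$. So (A2) holds.

For $x\in X$ define $Jx(a,b,f)=f(x)$. We have $\|Jx\|\le\|x\|$. Since $(1,n,p_nf/4)\in\Gamma$ for all $n$ and $f\in B_{X^*}$, we also have $\|Jx\|\ge\|x\|/4$. The condition $|f|_w\le1/a$ gives $Jx\in Z$.

In the row of $\gamma=(a,b,f)$ with $a<b$, the weighted sum of the functionals telescopes to $f_{n_{k+1}-1}$. Hence $|(Jx-CJx)(\gamma)|\le\|x\|/b$. If $a=b$, then $|(Jx-CJx)(\gamma)|\le s_{b-1}(Jx)$. Thus $Jx-CJx\in c_0(\Gamma)$, which means $Jx\in Y$. Theorem \ref{model} completes the proof.
\end{proof}

\begin{Cor}\label{tsirelson}
There is a Banach space $Y$ which is uniformly homeomorphic to $c_0$ but is not isomorphic to a subspace of $c_0$.
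\end{Cor}

\begin{proof}
Tsirelson's original space has summable Szlenk index \cite{KOS}. It is reflexive, and so does not embed into $c_0$. Apply Theorem \ref{embed} to it.
\end{proof}

{\it Remark.} Here the homeomorphism $Y\to c_0$ is Lipschitz. By \cite{GKL1}, its inverse cannot be Lipschitz as well.

\section{Retractions and liftings}

The two constructions of this section rest on the same estimate, which we prove in two steps.

\begin{Lem}\label{operators}
Suppose $W$ is separable and has summable Szlenk index. Let $T_j:E\to W$, $j\ge1$, be uniformly bounded finite-rank operators on a Banach space $E$, such that $(T_j^*f)$ converges in norm for each $f\in W^*$. Let $(m_j)_{j\ge0}$ be an increasing sequence of positive integers. After passing to a subsequence of $(T_j)$ and setting $T_0=0$, there is a constant $M$ such that
\begin{equation}\label{blocks}
\Big\|\sum_{i=1}^k(T_{j_i}-T_{j_{i-1}})y_i\Big\|\le M\max_i\|y_i\|
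\end{equation}
whenever $0\le j_0<\dots<j_k$, $k\le m_{j_0}$ and $y_1,\dots,y_k\in E$.
\end{Lem}

\begin{proof}
Let $L=\sup\|T_j\|$. Take maps $p_n$ on $B_{W^*}$ from Proposition \ref{approx}, for the sequence $(m_n)$. Each $p_n$ has finite range, and each $T_j^*$ is weak$^*$-to-norm continuous. We can therefore choose alternately integers $n_1<n_2<\cdots$ and the terms of the subsequence so that, for all $f\in B_{W^*}$,
\begin{align*}
\|(T_{j'}-T_j)^*p_{n_j}f\|&\le2^{-j}\qquad(j'>j),\\
\|T_l^*(f-p_{n_{j+1}}f)\|&\le2^{-j}\qquad(l\le j).
\end{align*}
For $1\le j<j'$ this gives
$$\|(T_{j'}-T_j)^*f\|\le2L\|p_{n_{j'+1}}f-p_{n_j}f\|+2^{1-j}.$$

Suppose $j_0\ge1$. The intervals $[n_{j_{i-1}},n_{j_i+1}]$ with $i$ odd do not overlap, except possibly at endpoints, and the same holds for $i$ even. Two applications of Proposition \ref{approx}(2) give
$$\sum_{i=1}^k\|(T_{j_i}-T_{j_{i-1}})^*f\|\le4L\kappa+2 .$$
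This yields \eqref{blocks} by duality. If $j_0=0$, then \eqref{blocks} holds with the constant $2Lm_0$.
\end{proof}

\begin{Lem}\label{sum}
Suppose $(T_j)_{j\ge0}$ satisfies \eqref{blocks}. There is a nondecreasing function $\Omega$, with $\Omega(t)\to0$ as $t\to0$, which has the following property. Let $N\ge0$, and let $(y_j)_{j\ge N}$ be a sequence in $E$ with $\|y_j\|\le t$. Assume that for each $l\ge0$ the set $\{j\ge N\}$ is the union of at most $m_{N+l}/2$ disjoint intervals, on each of which $(y_j)$ has oscillation at most $2^{-l}$. Then
$$\Big\|\sum_{j=N}^J(T_{j+1}-T_j)y_j\Big\|\le\Omega(t)\qquad(J\ge N).$$
\end{Lem}

\begin{proof}
Denote the sum by $\Sigma(y)$. If $z$ is constant on each of at most $m_{N+l}$ intervals covering $\{j\ge N\}$, then
$$\|\Sigma(z)\|\le(l+1)M\sup_j\|z_j\| .$$
To see this, apply \eqref{blocks} separately to each term with $j<N+l$, and once to the rest of the sum, which telescopes on each interval.

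Let $y^l$ take, on each interval of the $l$th partition, the first value of $y$ on that interval. For any $p\ge0$ we have $y=y^p+\sum_{l>p}(y^l-y^{l-1})$. The sequence $y^l-y^{l-1}$ is bounded by $3\cdot2^{-l}$ and has at most $m_{N+l}$ intervals of constancy. So we may take
$$\Omega(t)=M\inf_{p\ge0}\Big((p+1)t+3\sum_{l>p}(l+1)2^{-l}\Big).$$
\end{proof}

To check the hypothesis of Lemma \ref{sum} we use an elementary fact. If $\sum_j\|u_{j+1}-u_j\|\le R$, then the indices split into at most $R/\eta+1$ intervals on which $(u_j)$ has oscillation at most $\eta$.

The next proof is modeled on Kalton's Lipschitz retraction from the bidual of a space with an unconditional decomposition \cite{K1}. Lemma \ref{sum} takes the place of unconditionality.

\begin{Prop}\label{retract}
If $V$ has a shrinking basis and summable Szlenk index, there is a uniformly continuous retraction $\rho:V^{**}\to V$.
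\end{Prop}

\begin{proof}
After renorming we may assume that the basis is bimonotone. Let $T_j:V^{**}\to V$ be the second adjoints of the basis projections. Since the basis is shrinking, Lemma \ref{operators} applies, and we pass to the subsequence it gives for $m_j=14\cdot2^j$. The $1$-Lipschitz functions $d_j(w)=\|w-T_jw\|$ decrease to $d(w)=\operatorname{dist}(w,V)$.

For $w\notin V$ define $\lambda_j(w)\in[0,1]$ by
\begin{equation}\label{lambda}
d(w)\lambda_j(w)=\min\Big\{d(w),\ \max\big(0,\ d_j(w)-2d(w),\ 2d(w)-j\big)\Big\}.
\end{equation}
The sequence $(\lambda_j(w))_{j\ge0}$ starts at $1$, is nonincreasing, and is eventually $0$. Moreover
\begin{equation}\label{less}
\lambda_j(w)<1\quad\Longrightarrow\quad d_j(w)<3d(w)\ \text{ and }\ j>d(w).
\end{equation}
Put $\rho(w)=w$ for $w\in V$. For $w\notin V$ put
$$\rho(w)=\sum_{j\ge0}\lambda_j(w)(T_{j+1}-T_j)w=\sum_{j\ge1}\big(\lambda_{j-1}(w)-\lambda_j(w)\big)T_jw .$$
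The last sum is a convex combination, so \eqref{less} gives $\|\rho(w)-w\|\le3d(w)$.

Let $\delta=\|w-w'\|$. If one of the two points lies in $V$, then $\|\rho(w)-\rho(w')\|\le4\delta$. Otherwise let $N$ be the first index at which $\lambda_N(w)<1$ or $\lambda_N(w')<1$. By symmetry assume $\lambda_N(w)<1$. Since $(T_{j+1}-T_j)T_N=0$ for $j\ge N$,
$$\rho(w)-\rho(w')=\sum_{j\ge0}\lambda_j(w')(T_{j+1}-T_j)(w-w')+\sum_{j\ge N}(T_{j+1}-T_j)y_j,$$
where $y_j=(\lambda_j(w)-\lambda_j(w'))(w-T_Nw)$.

The first sum is a convex combination of vectors $T_j(w-w')$, so its norm is at most $\delta$. The right side of \eqref{lambda} is $3$-Lipschitz in $w$, and hence $d(w)|\lambda_j(w)-\lambda_j(w')|\le4\delta$. With \eqref{less} this gives
$$\|y_j\|\le12\delta,\qquad\sum_{j\ge N}\|y_{j+1}-y_j\|\le6d(w)\le6N.$$
As $6N2^l+1\le m_{N+l}/2$, Lemma \ref{sum} yields $\|\rho(w)-\rho(w')\|\le\delta+\Omega(12\delta)$.
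\end{proof}

\begin{Prop}\label{lift}
Suppose $W$ has a shrinking basis and summable Szlenk index. Let $Q:W\to V$ be a surjective operator such that $Q^*$ has a bounded linear left inverse $S$. For every uniformly continuous map $g:c_0\to V$ there is a uniformly continuous map $\tilde g:c_0\to W$ with $Q\tilde g=g$.
\end{Prop}

\begin{proof}
We may assume $g(0)=0$. For $j\ge0$ define $\pi_j:c_0\to c_0$ by
$$(\pi_j\xi)_i=\sgn\xi_i\,\big(|\xi_i|-r_j(\xi)\big)_+,\qquad r_j(\xi)=\max\Big(\sup_{i>j}|\xi_i|,\ 2\|\xi\|-j\Big).$$
The map $\pi_j$ is $3$-Lipschitz, and $\pi_j\xi=0$ if $\|\xi\|\ge j$. Its range is bounded and lies in the span of the first $j$ unit vectors. If $\xi$ is finitely supported, then $\pi_j\xi=\xi$ for large $j$. Since $r_j(\xi)$ is nonincreasing in $j$,
\begin{equation}\label{BV}
\sum_{j\ge0}\|\pi_{j+1}\xi-\pi_j\xi\|\le\|\xi\| .
\end{equation}
Put $g_j=g\circ\pi_j$. Each $g_j$ has relatively compact range, and $g_0=0$. Choose $\eta_l>0$ with $\omega(g,\eta_l)\le2^{-l-1}$. Then choose an increasing sequence of integers $(m_j)$ with
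$$m_{N+l}\ge(4N+8)/\eta_l+2\qquad(N,l\ge0).$$

Let $R_j$ be the basis projections of $W$, and put $T_j=R_j^{**}S^*|_V:V\to W$. Then $T_j^*f=SR_j^*f\to Sf$ in norm for every $f\in W^*$. Since $SQ^*=I$, we get $QT_jv\to v$ weakly for every $v\in V$. The space $V$ is separable. By Mazur's theorem we may therefore replace $T_j$ by a convex combination of $T_j,T_{j+1},\dots$ so that $QT_jv\to v$ in norm for every $v$. This convergence is uniform on compact sets. Passing to a subsequence, we arrange that
\begin{equation}\label{error}
\|(I-QT_j)(g_j\xi-g_{j-1}\xi)\|\le2^{-j}\qquad(\xi\in c_0,\ j\ge1),
\end{equation}
and that this remains true for all further subsequences of $(T_j)$. By Lemma \ref{operators} we may also assume \eqref{blocks}, with $T_0=0$.

For finitely supported $\xi$ define the finite sum
$$\sigma(\xi)=\sum_{j\ge1}T_j(g_j\xi-g_{j-1}\xi).$$
Let $\xi,\xi'$ be finitely supported, with $\delta=\|\xi-\xi'\|\le1$. Put $y_j=g_j\xi-g_j\xi'$, and let $N$ be the integer part of $\min(\|\xi\|,\|\xi'\|)$. Then $y_j=0$ for $j\le N$, and $\|y_j\|\le t:=\omega(g,3\delta)$ for all $j$. For large $J$, summation by parts gives
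$$\sigma(\xi)-\sigma(\xi')=T_Jy_J-\sum_{j=N}^{J-1}(T_{j+1}-T_j)y_j .$$
By \eqref{BV}, the sequence $(\pi_j\xi,\pi_j\xi')$ has total variation at most $2N+4$ in $c_0\oplus_1c_0$. So the indices split into at most $(2N+4)/\eta_l+1\le m_{N+l}/2$ intervals on which $(y_j)$ has oscillation at most $2^{-l}$. Lemma \ref{sum} gives
$$\|\sigma(\xi)-\sigma(\xi')\|\le t\sup_j\|T_j\|+\Omega(t).$$
Hence $\sigma$ extends to a uniformly continuous map $c_0\to W$.

The map $e=g-Q\sigma$ is uniformly continuous. For finitely supported $\xi$,
$$e(\xi)=\sum_{j\ge1}(I-QT_j)(g_j\xi-g_{j-1}\xi).$$
By \eqref{error}, the $j$th term ranges over a relatively compact subset of $2^{-j}B_V$. So $e(c_0)$ lies in a compact set. By the Bartle--Graves theorem (see \cite{BeL}), $Q$ has a continuous right inverse $\beta$, and $\beta$ is uniformly continuous on that compact set. We take $\tilde g=\sigma+\beta\circ e$.
\end{proof}

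The use of sections to produce uniform homeomorphisms comes from \cite{AL} and was developed extensively by Kalton \cite{K2}. Some restriction on $W$ is needed in the next theorem: there are separable $\mathcal L_\infty$-spaces whose quotient maps onto $c_0$ have no uniformly continuous section \cite{Su}.

\begin{Thm}\label{split}
Suppose $W^*\cong\ell_1$ and $W$ has summable Szlenk index. Let $Q:W\to V$ be a surjective operator such that $Q^*(V^*)$ is complemented in $W^*$. Then $Q$ has a uniformly continuous right inverse, and $W\sim\ker Q\oplus V$.
\end{Thm}

\begin{proof}
We may assume that $V$ is infinite-dimensional. Then $V^*\cong\ell_1$, by Pe\l czy\'nski's theorem on complemented subspaces of $\ell_1$. A space whose dual has a basis has a shrinking basis \cite{JRZ}, and this applies to $W$ and $V$. As a quotient of $W$, the space $V$ has summable Szlenk index. Let $\rho:V^{**}\to V$ be given by Proposition \ref{retract}.

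By Aharoni's theorem \cite{A} there is a bi-Lipschitz embedding $\alpha:V\to c_0$. Since $V^{**}\cong\ell_\infty$, the map $\alpha^{-1}:\alpha(V)\to V$ extends to a Lipschitz map $h:c_0\to V^{**}$. Let $\tilde g$ be the lifting of $g=\rho\circ h$ given by Proposition \ref{lift}. Then $s=\tilde g\circ\alpha$ is a uniformly continuous right inverse of $Q$. The map $(x,v)\mapsto x+s(v)$ is a uniform homeomorphism of $\ker Q\oplus V$ onto $W$, with inverse $w\mapsto(w-s(Qw),Qw)$.
\end{proof}

\section{Uniform and Lipschitz classification}

We can now prove the converse of Theorem \ref{necessary}.

\begin{Thm}\label{main}
A Banach space $X$ is uniformly homeomorphic to $c_0$ if and only if $X^*\cong\ell_1$ and $X$ has summable Szlenk index.
\end{Thm}

\begin{proof}
Suppose $X^*\cong\ell_1$ and $X$ has summable Szlenk index. By Theorem \ref{embed} we may regard $X$ as a subspace of a space $Y\sim c_0$. By Theorem \ref{necessary}, $Y^*\cong\ell_1$ and $Y$ has summable Szlenk index. Since $X^*\cong\ell_1$, the restriction map $Y^*\to X^*$ has a bounded linear right inverse, so $X^\perp$ is complemented in $Y^*$. Theorem \ref{split}, applied to the quotient map onto $V=Y/X$, gives $c_0\sim X\oplus V$.

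We now use Pe\l czy\'nski's decomposition method. A uniform homeomorphism which fixes the origin induces, coordinatewise, a uniform homeomorphism of $c_0$-sums. Therefore
\begin{equation}\label{absorb}
c_0\cong c_0(c_0)\sim c_0(X\oplus V)\cong X\oplus c_0(X\oplus V)\sim X\oplus c_0 .
\end{equation}

It remains to show that $X\sim X\oplus c_0$. We need a suitable quotient map onto $c_0$; compare \cite[Section 4]{AGM}. Let $(u_n)$ be a basis of $X^*$ equivalent to the unit vector basis of $\ell_1$, and let $(u_{n_k})$ be a weak$^*$-convergent subsequence. The functionals $f_k=u_{n_{2k}}-u_{n_{2k-1}}$ are weak$^*$-null, so $Qx=(f_k(x))_k$ defines an operator $Q:X\to c_0$. Its adjoint has a left inverse, which sends $u_{n_{2k}}$ to the $k$th unit vector of $\ell_1$ and the other $u_n$ to $0$. Thus $Q$ is onto and Theorem \ref{split} applies. Hence
$$X\sim\ker Q\oplus c_0\cong\ker Q\oplus c_0\oplus c_0\sim X\oplus c_0,$$
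and \eqref{absorb} gives $X\sim c_0$. The other implication is Theorem \ref{necessary}.
\end{proof}

\begin{Cor}
There is a Banach space which is uniformly homeomorphic to $c_0$ and has no subspace isomorphic to $c_0$.
\end{Cor}

\begin{proof}
In \cite[Section 5]{AGM} an asymptotic $c_0$ space is constructed whose dual is isomorphic to $\ell_1$ and which does not contain $c_0$. In an asymptotic $c_0$ space, every weakly null tree of finite height in the unit ball has a branch whose sum is bounded by a constant independent of the height. By \cite[Theorem 4.10]{GKL}, the Szlenk index is then summable.
\end{proof}

{\it Remarks.} 1) Both conditions in Theorem \ref{main} are also necessary for coarse Lipschitz equivalence with $c_0$ (see \cite[Section 6]{CFL}). So a space which is coarse Lipschitz equivalent to $c_0$ is uniformly homeomorphic to $c_0$.

2) The separable spaces with an equivalent asymptotically uniformly flat norm are the isomorphs of subspaces of $c_0$ \cite{GKL1}. By Corollary \ref{tsirelson}, this class is not stable under uniform homeomorphisms. This settles \cite[Problem 6.8]{CFL}.

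3) We do not have a description of the spaces which are uniformly homeomorphic to a subspace of $c_0$.

\medskip
We turn to Lipschitz isomorphisms. The Gorelik principle, in the form \cite[Proposition 5.1]{GKL}, has the following special case.

\begin{Prop}\label{gorelik}
Let $\Phi:X\to Y$ be a homeomorphism with $\Lip(\Phi^{-1})\le D$, let $X_0\subset X$ be a closed subspace of finite codimension, and let $0<s<r/(2D)$. There is a compact set $A\subset Y$ such that $sB_Y\subset A+\Phi(rB_{X_0})$.
\end{Prop}

Let $U:X\to Y$ be a bijection with $\Lip(U)\le1$ and $\Lip(U^{-1})\le D$. For a weak$^*$-compact convex set $K\subset X^*$ put $h_K(v)=\sup_{f\in K}f(v)$, with $h_\emptyset=-\infty$. Define
$$K^U=\{y^*\in B_{Y^*}:\ y^*(Ux-Ux')\le h_K(x-x')\text{ for all }x,x'\in X\}.$$
This set is weak$^*$-compact and convex, and it is empty if $K$ is empty.

In \cite{GKL1,GKL} difference quotients of $U$ are used in this way to transfer the dual unit ball, and the Gorelik principle is applied at the midpoint of a segment. We apply the same idea to every $K$, with a perturbation whose size depends on a slice of $K$. The conclusion can then be iterated transfinitely.

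\begin{Lem}\label{transfer}
If $\epsilon=16D\delta>0$, then $\hat\iota_\epsilon(K^U)\subset(\hat\iota_\delta K)^U$.
\end{Lem}

\begin{proof}
We may assume $K\ne\emptyset$. Let $y^*\in\iota_\epsilon(K^U)$ and $x,v\in X$. Let $\beta$ be a real number with $\beta>f(v)$ for all $f\in\iota_\delta K$. Since the right side of the inclusion is weak$^*$-closed and convex, it suffices to prove
\begin{equation}\label{goal}
y^*\big(U(x+v)-U(x-v)\big)\le2\beta .
\end{equation}
Put $H=h_K(v)$ and choose $f_0\in K$ with $f_0(v)=H$. If $\beta\ge H$, then \eqref{goal} holds because $y^*\in K^U$. So assume $\beta<H$.

The slice $S=\{f\in K:f(v)\ge\beta\}$ is weak$^*$-compact and disjoint from $\iota_\delta K$. Hence there are $f_1,\dots,f_n\in S$ such that every element of $S$ is within $\delta$ of one of them. Put $X_0=\bigcap_{i=0}^n\ker f_i$ and $r=(H-\beta)/\delta$. We claim that
\begin{equation}\label{flat}
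h_K(v+z)\le2H-\beta\qquad(z\in rB_{X_0}).
\end{equation}
If $f\in S$, then $f(z)\le\delta r=H-\beta$, so $f(v+z)\le2H-\beta$. If $f\in K\setminus S$, put $\mu=(H-\beta)/(H-f(v))\in(0,1)$. Then $\mu f+(1-\mu)f_0\in S$, so $\mu f(z)\le H-\beta$. This gives $f(v+z)\le H$, and \eqref{flat} is proved.

Fix $0<s<r/(2D)$ and $\theta>0$. Let $A$ be given by Proposition \ref{gorelik} for the map $\Phi(z)=U(x+z)-U(x-v)$. On bounded sets, weak$^*$-convergence is uniform on $A$. Since $y^*\in\iota_\epsilon(K^U)$, there is therefore $y_1^*\in K^U$ with $\|y_1^*-y^*\|>\epsilon/2$ and $|y_1^*-y^*|\le\theta$ on $A$. It follows that some $z\in rB_{X_0}$ satisfies
$$(y_1^*-y^*)\big(U(x+z)-U(x-v)\big)\ge\frac{s\epsilon}2-\theta .$$
Using $y^*,y_1^*\in K^U$ and \eqref{flat}, we obtain
\begin{align*}
y^*\big(U(x+v)&-U(x-v)\big)+\frac{s\epsilon}2-\theta\\
&\le y^*\big(U(x+v)-U(x+z)\big)+y_1^*\big(U(x+z)-U(x-v)\big)\\
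&\le h_K(v-z)+h_K(v+z)\le4H-2\beta .
\end{align*}
Let $\theta\to0$ and $s\to r/(2D)$. Then $s\epsilon/2\to4\delta r=4(H-\beta)$, and \eqref{goal} follows.
\end{proof}

\begin{Thm}\label{lip}
Let $U:X\to Y$ be a Lipschitz isomorphism between Banach spaces, and put $D=\Lip(U)\Lip(U^{-1})$. Then, as ordinals,
$$\Cz(X,16D\epsilon)\le\Cz(Y,\epsilon)\le\Cz\big(X,\epsilon/(16D)\big)\qquad(\epsilon>0).$$
In particular $\Cz(X)=\Cz(Y)$. If the spaces are separable, then $\Sz(X)=\Sz(Y)$.
\end{Thm}

\begin{proof}
After multiplying $U$ by a scalar we may assume $\Lip(U)=1$. Put $\delta=\epsilon/(16D)$ and $K_\alpha=\hat\iota_\delta^\alpha B_{X^*}$. We show by induction that
$$\hat\iota_\epsilon^\alpha B_{Y^*}\subset K_\alpha^U$$
for every ordinal $\alpha$. For $\alpha=0$ this holds because $\Lip(U)=1$. The successor step is Lemma \ref{transfer}. If $\alpha$ is a limit ordinal, compactness gives $h_{K_\alpha}=\inf_{\alpha'<\alpha}h_{K_{\alpha'}}$, and hence $K_\alpha^U=\bigcap_{\alpha'<\alpha}K_{\alpha'}^U$.

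Thus $\Cz(Y,\epsilon)\le\Cz(X,\delta)$, and the other inequality follows by symmetry. Finally, $\Cz(X)=\Sz(X)$ for every separable Banach space $X$, by a theorem of Lancien, Proch\'azka and Raja \cite[Corollary 5.11]{LPR}.
\end{proof}

\begin{Cor}\label{CK}
Let $K$ and $L$ be infinite compact metric spaces. If $C(K)$ and $C(L)$ are Lipschitz isomorphic, then they are linearly isomorphic.
\end{Cor}

\begin{proof}
By results of Bessaga and Pe\l czy\'nski, Samuel, and Milutin, two such spaces with the same Szlenk index are linearly isomorphic; see \cite{Ro}.
\end{proof}

{\it Remark.} Theorem \ref{lip} is quantitative for the convex index only. We do not know whether the function $\epsilon\mapsto\Sz(X,\epsilon)$ satisfies the same inequalities.

\begin{thebibliography}{99}
\bibitem{A} I. Aharoni, Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$, Israel J. Math. 19 (1974), 284--291.
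\bibitem{AL} I. Aharoni and J. Lindenstrauss, Uniform equivalence between Banach spaces, Bull. Amer. Math. Soc. 84 (1978), 281--283.
\bibitem{AGM} S. A. Argyros, I. Gasparis and P. Motakis, On the structure of separable $\mathcal L_\infty$-spaces, Mathematika 62 (2016), 685--700.
\bibitem{BaL} F. P. Baudier and G. Lancien, Asymptotic and nonlinear geometries of Banach spaces and their interactions, arXiv:2512.00817.
\bibitem{BeL} Y. Benyamini and J. Lindenstrauss, Geometric nonlinear functional analysis, Vol. 1, Amer. Math. Soc., 2000.
\bibitem{BD} J. Bourgain and F. Delbaen, A class of special $\mathcal L_\infty$ spaces, Acta Math. 145 (1980), 155--176.
\bibitem{CFL} R. M. Causey, A. Fovelle and G. Lancien, Asymptotic smoothness in Banach spaces, three-space properties and applications, arXiv:2110.06710.
\bibitem{CHRS} M. C\'uth, J. Havelka, J. Rondo\v s and B. Sar\i, The classification of $C(K)$ spaces for countable compacta by positive isomorphisms, arXiv:2601.11463.
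\bibitem{D} Y. Dutrieux, Lipschitz-quotients and the Kunen-Martin theorem, Comment. Math. Univ. Carolin. 42 (2001), 641--648.
\bibitem{FOS} D. Freeman, E. Odell and Th. Schlumprecht, The universality of $\ell_1$ as a dual space, Math. Ann. 351 (2011), 149--186.
\bibitem{GKL1} G. Godefroy, N. J. Kalton and G. Lancien, Subspaces of $c_0(\mathbb N)$ and Lipschitz isomorphisms, Geom. Funct. Anal. 10 (2000), 798--820.
\bibitem{GKL} G. Godefroy, N. J. Kalton and G. Lancien, Szlenk indices and uniform homeomorphisms, Trans. Amer. Math. Soc. 353 (2001), 3895--3918; arXiv:math/9911017.
\bibitem{JLS} W. B. Johnson, J. Lindenstrauss and G. Schechtman, Banach spaces determined by their uniform structures, Geom. Funct. Anal. 6 (1996), 430--470.
\bibitem{JRZ} W. B. Johnson, H. P. Rosenthal and M. Zippin, On bases, finite dimensional decompositions and weaker structures in Banach spaces, Israel J. Math. 9 (1971), 488--506.
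\bibitem{K1} N. J. Kalton, Lipschitz and uniform embeddings into $\ell_\infty$, Fund. Math. 212 (2011), 53--69.
\bibitem{K2} N. J. Kalton, The uniform structure of Banach spaces, Math. Ann. 354 (2012), 1247--1288.
\bibitem{K3} N. J. Kalton, Examples of uniformly homeomorphic Banach spaces, Israel J. Math. 194 (2013), 151--182.
\bibitem{KOS} H. Knaust, E. Odell and Th. Schlumprecht, On asymptotic structure, the Szlenk index and UKK properties in Banach spaces, Positivity 3 (1999), 173--199.
\bibitem{LPR} G. Lancien, A. Proch\'azka and M. Raja, Szlenk indices of convex hulls, J. Funct. Anal. 272 (2017), 498--521.
\bibitem{OA} OpenAI, Lipschitz equivalent separable Banach spaces need not be linearly isomorphic, preprint, September 2026, github.com/openai/math.
\bibitem{R} M. Ribe, Existence of separable uniformly homeomorphic nonisomorphic Banach spaces, Israel J. Math. 48 (1984), 139--147.
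\bibitem{Ro} H. P. Rosenthal, The Banach spaces $C(K)$, in: Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1547--1602.
\bibitem{Su} J. Su\'arez, Separable $\mathcal L_\infty$-spaces with Kalton's property $Q$, arXiv:2611.12764.
\end{thebibliography}

\end{document}
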